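\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dcut}{d_{\square}}
\newcommand{\deltacut}{\delta_{\square}}

\title{On the query complexity of estimating the cut distance to hereditary graph properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cP$ be a hereditary graph property that contains every $K_5$-free graph,
but not every graph. We prove that testing $\cP$ with respect to the cut
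distance, and estimating this distance, have query complexity
$2^{\eps^{-\Theta(1)}}$. Likewise, for $r\ge5$, the Removal Lemma for $K_r$ in
the cut norm holds with exponential bounds of Frieze--Kannan type, and such
bounds are necessary.
\end{abstract}

\maketitle

\section{Introduction and main results}

A property tester inspects a small random part of a large graph and decides
whether the graph has a given property or is far from having it. The subject
goes back to Goldreich, Goldwasser and Ron~\cite{GGR}. By now it is well
understood which properties can be tested with a bounded number of queries, and
the main open problems concern the size of this number; see the survey of
Gishboliner and Shapira~\cite{GS}.

Our algorithms are randomized, are given the order of the input graph, and may
ask adaptively whether pairs of vertices are adjacent. A \emph{graph property}
is a class of graphs closed under isomorphism, and it is \emph{hereditary} if it
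is closed under taking induced subgraphs. For graphs $\Gamma$ and $\Gamma'$ on
the same set $V$ of $n$ vertices, the \emph{edit distance} and the \emph{cut
distance} are
\[
d_1(\Gamma,\Gamma')=\frac{|E(\Gamma)\triangle E(\Gamma')|}{n^2}
\quad\text{and}\quad
\dcut(\Gamma,\Gamma')=\max_{S,T\subseteq V}
\frac{|e_\Gamma(S,T)-e_{\Gamma'}(S,T)|}{n^2},
\]
where $e_\Gamma(S,T)$ counts the adjacent ordered pairs in $S\times T$. Note
that $\dcut\le2d_1$. For either distance $d$, let $d(\Gamma,\cP)$ be the least
distance from $\Gamma$ to a member of $\cP$ on $V$. An \emph{$\eps$-tester} with
respect to $d$ accepts each member of $\cP$, and rejects each graph with
$d(\Gamma,\cP)>\eps$, with probability at least $2/3$. An
\emph{$\eps$-estimator} determines $d(\Gamma,\cP)$ up to an additive error
$\eps$ with probability at least $2/3$. We write $t(F,\Gamma)$ for the
probability that a random map $V(F)\to V(\Gamma)$ sends edges to edges.
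Logarithms are binary.

For the edit distance, hereditary properties have testers with a bounded number
of queries by a theorem of Alon and Shapira~\cite{AS08}, and hence estimators by
a theorem of Fischer and Newman~\cite{FN}. Hoppen, Kohayakawa, Lang, Lefmann and
Stagni~\cite{HKLLS} used the Frieze--Kannan Regularity Lemma~\cite{FK} to bound
the cost of estimation in terms of the Removal Lemma for the property. Their
bound was improved by Gishboliner, Kushnir and Shapira~\cite{GKS}, and Carenini
and Seth~\cite{CS} recently showed that estimation costs only polynomially more
than testing. What remains is the cost of the Removal Lemma itself. For
$K_r$-freeness, Fox~\cite{Fox} bounds it by a tower of height $O(\log(1/\eps))$.
The best published lower bounds that we know of, for this property and for
induced $H$-freeness, have the form $(1/\eps)^{c\log(1/\eps)}$. They all come
from Behrend's construction~\cite{Behrend}, through the work of Ruzsa and
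Szemer\'edi~\cite{RS}, Alon~\cite{Alon}, and Alon and Shapira~\cite{AS06}.

Towers disappear if the error is measured in the cut distance. Lov\'asz and
Szegedy~\cite{LSz} observed that every property then becomes testable, and the
sampling results of Borgs, Chayes, Lov\'asz, S\'os and
Vesztergombi~\cite{BCLSV} give a bound that is exponential in a power of
$1/\eps$. One might hope for much more when the property is hereditary. Indeed,
Fox and Wei~\cite{FW} proved that every hereditary property of large
permutations can be tested in the analogous distance with a polynomial number of
queries. Frieze--Kannan partitions may need exponentially many
classes~\cite{CF}, but this alone is no obstacle, as the polynomial estimators
for the maximum cut show~\cite{GGR}.

Our main result is that for graphs the exponential bound is the truth.

\begin{theorem}\label{thm:main}
Let $\cP$ be a hereditary property other than the class of all graphs. Suppose
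that $\cP$ contains all $K_5$-free graphs, or the complements of all $K_5$-free
graphs. There is $c=c(\cP)>0$ such that the following hold for all sufficiently
small $\eps>0$, with respect to the cut distance.
\begin{enumerate}[\upshape(a)]
\item $\cP$ has an $\eps$-tester and an $\eps$-estimator making at most
$2^{\eps^{-135}}$ queries.
\item Every $\eps$-tester and every $\eps$-estimator for $\cP$ makes at least
$2^{\eps^{-c}}$ queries in the worst case.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} applies to $H$-freeness whenever $H$ contains $K_5$.
Since the Ramsey number $R(5,5)$ is at most $\binom84=70$, it also applies to
induced $H$-freeness for \emph{every} graph $H$ on at least $70$ vertices. Its
combinatorial counterpart determines the shape of the Removal Lemma in the cut
norm.

\begin{theorem}\label{thm:removal}
For every $r\ge5$ there is $c=c(r)>0$ such that the following hold for all
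sufficiently small $\eps>0$.
\begin{enumerate}[\upshape(a)]
\item Every graph $\Gamma$ with $t(K_r,\Gamma)\le2^{-\eps^{-135}}$ is within cut
distance $\eps$ of a $K_r$-free graph.
\item There are arbitrarily large graphs $\Gamma$ with
$t(K_r,\Gamma)\le2^{-\eps^{-c}}$ whose cut distance from every $K_r$-free graph
exceeds $\eps$.
\end{enumerate}
\end{theorem}

In both theorems, part~(a) is a short deduction from~\cite{BCLSV}, and the
contribution of this paper is part~(b). Because $\dcut\le2d_1$, the lower bounds
also hold for the edit distance, where they go beyond the Behrend-type bounds
above. The cut distance asks for more: we must rule out repairs that change a
large proportion of the edges while nearly preserving every cut. Our method
needs five vertices. It says nothing about $K_3$ and $K_4$, and in particular it
does not improve the bounds for the triangle Removal Lemma.

The proof has two parts. In Section~\ref{sec:exposed} we introduce
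\emph{exposed configurations} and derive both theorems from their existence.
Roughly speaking, these are $5$-partite graphs with exponentially few cliques
that are well spread over the edges, and whose edge sets can be recovered from
cut statistics. In Section~\ref{sec:exist} we construct them (see
Theorem~\ref{thm:exist}). As in Behrend's construction, many linear equations
are verified by one sum of squares. A congruence becomes an equation once its
carry is known, and the price of fixing the carries is one of the two losses in
that construction; see Linial and Shraibman~\cite{LS} for this point of view. We
avoid this price by hiding the carries, with tools borrowed from cryptography.
These are Shamir's secret sharing~\cite{Shamir}, the multiplication of shares of
Ben-Or, Goldwasser and Wigderson~\cite{BGW}, proofs about shared data
(see~\cite{BBCGI}), and the square arrays used for private information
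retrieval~\cite{CGKS}.

\section{Exposed configurations}\label{sec:exposed}

Let $X$ and $Y$ be finite sets. For $f\colon X\times Y\to\ZZ$, let $\|f\|$ be
the least value of $\sum_i|c_i|$ over all representations
$f=\sum_ic_i\mathbf 1_{S_i\times T_i}$ with real $c_i$. We have
\[
\max|f|\le\|f\|,\qquad\|f+g\|\le\|f\|+\|g\|,\qquad\|fg\|\le\|f\|\,\|g\|.
\]
A function of one variable with values in $\{0,\dots,Q\}$ has norm at most $Q$.
Composing $f$ with maps $X'\to X$ and $Y'\to Y$ does not increase its norm.
Throughout, $ab$ ranges over the ten pairs of elements of $[5]$.

\begin{definition}\label{def:exposed}
An \emph{exposed $(N,C)$-configuration} consists of finite sets
$X_1,\dots,X_5$ and sets $E_{ab}\subseteq X_a\times X_b$ with the following
properties. Here $x\in X_1\times\dots\times X_5$ is called a \emph{clique} if
$(x_a,x_b)\in E_{ab}$ for all $ab$.
\begin{enumerate}[\upshape(i)]
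\item At most a $2^{-N}$ proportion of all tuples are cliques.
\item There is a probability measure $\mu$ on the cliques whose marginal on each
$X_a\times X_b$ is pointwise at most $N^C$ times the uniform measure.
\item For each $ab$ there is $g_{ab}\colon X_a\times X_b\to\ZZ_{\ge0}$ with
$\|g_{ab}\|\le N^C$ that vanishes on $E_{ab}$, and such that
$g_{ab}^{-1}(0)\setminus E_{ab}$ has density at most $N^{-\log N}$ in
$X_a\times X_b$.
\end{enumerate}
\end{definition}

Condition~(ii) says that the cliques cannot be destroyed by deleting few edges.
Condition~(iii) will force every graph that is close in the cut distance to be
close in the edit distance.

\begin{lemma}\label{lem:graph}
Let $C\ge1$, let $F$ be a graph on $h\ge5$ vertices, and put
$C_F=C\binom h5+C+1$. If $N$ is sufficiently large and an exposed
$(N,C)$-configuration exists, then there are arbitrarily large graphs $\Gamma$
with $t(K_5,\Gamma)\le2^{-N}$ such that every $\Gamma'$ with
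$\dcut(\Gamma,\Gamma')\le N^{-C_F}$ contains an induced copy of $F$.
\end{lemma}

We postpone the proof and first deduce our main results. Let $\deltacut$ be the
cut pseudometric of~\cite{BCLSV}, which compares graphs of arbitrary orders
through fractional overlays of their vertex sets.

\begin{theorem}[{\cite[Theorems~2.3 and~2.9]{BCLSV}}]\label{thm:bclsv}
If $\Gamma$ and $\Gamma'$ have the same order, then
$\dcut(\Gamma,\Gamma')\le32\,\deltacut(\Gamma,\Gamma')^{1/67}$ after a suitable
relabelling of $\Gamma'$. If $S$ is a uniformly random set of $k$ vertices of
$\Gamma$, then $\deltacut(\Gamma,\Gamma[S])\le10/\sqrt{\log k}$ with probability
at least $1-\exp(-k^2/(2\log k))$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main}(a) and~\ref{thm:removal}(a)]
Let $k$ be the least integer with $32(20/\sqrt{\log k})^{1/67}\le\eps/3$, so
that $\log k=O(\eps^{-134})$, and let $\Gamma$ have $n$ vertices.

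If $n\le k$, the estimator reads all of $\Gamma$. Otherwise it samples a set $S$
of $k$ vertices, looks for an $n$-vertex graph $\Gamma^*$ with
$\deltacut(\Gamma^*,\Gamma[S])\le10/\sqrt{\log k}$, and outputs
$\dcut(\Gamma^*,\cP)$. With probability at least $2/3$, the graph $\Gamma$ is
itself a candidate for $\Gamma^*$. In this case
$\deltacut(\Gamma,\Gamma^*)\le20/\sqrt{\log k}$, and the error is at most
$\eps/3$. Comparing the output with $\eps/2$ gives an $\eps$-tester.

Now suppose that $t(K_r,\Gamma)\le2^{-\eps^{-135}}$, which is less than
$k^{-2r}$ for small $\eps$. If $n\le k^2$, then $\Gamma$ is $K_r$-free.
Otherwise the expected number of copies of $K_r$ in $\Gamma[S]$ is at most
$2k^r\cdot k^{-2r}$. Hence some $\Gamma[S]$ is $K_r$-free and satisfies
$\deltacut(\Gamma,\Gamma[S])\le10/\sqrt{\log k}$. A nearly balanced $n$-vertex
blow-up $\Gamma^*$ of $\Gamma[S]$ is $K_r$-free and has
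$\deltacut(\Gamma^*,\Gamma[S])\le2k/n\le2/k$. Thus
$\deltacut(\Gamma,\Gamma^*)\le20/\sqrt{\log k}$, and we apply
Theorem~\ref{thm:bclsv} once more.
\end{proof}

\begin{theorem}\label{thm:reduction}
Suppose that, for some constant $C$, exposed $(N,C)$-configurations exist for
all large integers $N$. Then Theorems~\ref{thm:main}(b)
and~\ref{thm:removal}(b) hold.
\end{theorem}

\begin{proof}
Complementation preserves $\dcut$, so we may assume that $\cP$ contains all
$K_5$-free graphs. Fix $F\notin\cP$; it has at least five vertices. Put
$N=\lfloor\eps^{-1/C_F}\rfloor$ and $s=\lfloor2^{N/6}\rfloor$, and let $\Gamma$
be a graph on $n\ge s$ vertices given by Lemma~\ref{lem:graph}. As $\cP$ is
hereditary, $\dcut(\Gamma,\cP)>\eps$. When $\cP$ is $K_r$-freeness, this is
Theorem~\ref{thm:removal}(b), because $t(K_r,\Gamma)\le t(K_5,\Gamma)$.

A map $\pi\colon[n]\to V(\Gamma)$ defines a graph $\Gamma_\pi$ on $[n]$, in
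which two vertices are adjacent if their images are. Let $\pi_1$ be a random
bijection, so that $\dcut(\Gamma_{\pi_1},\cP)>\eps$. To define $\pi_0$, choose
independent uniform vertices $v_1,\dots,v_s$ of $\Gamma$, and send each element
of $[n]$ to $v_i$ for an independent uniform index $i\in[s]$. The graph
$\Gamma_{\pi_0}$ is $K_5$-free, and so lies in $\cP$, except with probability at
most $s^52^{-N}\le2^{-N/6}$.

An algorithm making $q$ queries touches at most $2q$ vertices. Reveal the image
of a vertex when it is first touched. For each of $\pi_0$ and $\pi_1$, the
sequence of images can be coupled to agree with a sequence of independent
uniform vertices, except with probability at most $(2q)^2/s$. The probabilities
of accepting the two random inputs therefore differ by at most $8q^2/s$. For an
$\eps$-tester they differ by at least $1/3-2^{-N/6}$, whence $q\ge2^{N/13}$.
Finally, an $\eps$-estimator yields a $3\eps$-tester, so both bounds hold with
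$c=1/(2C_F)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Let $V(F)=[h]$ and $H=\binom h5$. For every $5$-set $J\subseteq[h]$, take a copy
$(X^J_i,E^J_{ij},\mu^J,g^J_{ij})$ of the configuration with its five classes
indexed by $J$. For a suitably divisible $n$, let $V_1,\dots,V_h$ be disjoint
sets of size $n/h$, and map $V_i$ onto $\prod_{J\ni i}X^J_i$ with fibres of
equal size. Join $u\in V_i$ to $v\in V_j$ if $ij\in E(F)$ and, for every
$J\supseteq\{i,j\}$, the $J$-coordinates of $u$ and $v$ form a pair in
$E^J_{ij}$. This defines $\Gamma$. A copy of $K_5$ meets five distinct classes,
so~(i) gives $t(K_5,\Gamma)\le2^{-N}$.

Let $\dcut(\Gamma,\Gamma')\le\eta:=N^{-C_F}$. Identify graphs with their
adjacency functions. For every integer function $g$ on $V_i\times V_j$, the
definitions of the two norms give
\begin{equation}\label{eq:dual}
\bigl|\EE_{u\in V_i,\,v\in V_j}\;g(u,v)\bigl(\Gamma'(u,v)-\Gamma(u,v)\bigr)\bigr|
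\le h^2\eta\,\|g\|.
\end{equation}
If $ij\in E(F)$, take $g=\sum_{J\supseteq\{i,j\}}g^J_{ij}$. This function
vanishes on the edges of $\Gamma$ and is at least $1$ wherever it is nonzero.
By~\eqref{eq:dual} and~(iii), the density of $E(\Gamma')\setminus E(\Gamma)$ in
$V_i\times V_j$ is at most
\[
\rho:=h^2HN^C\eta+HN^{-\log N}.
\]
Taking $g=1$, we see that the density of $E(\Gamma)\setminus E(\Gamma')$ is at
most $\rho+h^2\eta\le2\rho$. If $ij\notin E(F)$, then $\Gamma$ is empty on
$V_i\times V_j$ and $\Gamma'$ has density at most $h^2\eta$ there. In both
cases the graphs differ on at most a $3\rho$ proportion of $V_i\times V_j$.

Sample a clique from each $\mu^J$ independently, and let $v_i$ be a uniform
vertex of $V_i$ with the resulting coordinates. Then $v_1,\dots,v_h$ induce $F$
in $\Gamma$. By~(ii), the law of each pair $(v_i,v_j)$ is at most $N^{CH}$ times
uniform. So these vertices fail to induce $F$ in $\Gamma'$ with probability at
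most $3h^2N^{CH}\rho=O(1/N)<1$.
\end{proof}

\section{Exposed configurations exist}\label{sec:exist}

It is convenient to think of the coordinates of
$x\in X=X_1\times\dots\times X_5$ as being held by five \emph{parties}. A
\emph{pair function} is an integer function of the data of two specified
parties. A \emph{system} on $X$ is a finite list of congruences
\[
\varphi_1(x_1)+\dots+\varphi_5(x_5)\equiv0\pmod m,
\]
where the modulus $m\ge2$ and the functions $\varphi_a\colon X_a\to\ZZ$ are
arbitrary and may vary along the list. Its \emph{weight} is the sum of $\log m$
over the list.

An \emph{extension} of $X$ consists of finite sets $Y_1,\dots,Y_5$ and, for each
$x\in X$, a random tuple $y\in Y_1\times\dots\times Y_5$ such that every pair
$(y_a,y_b)$ is uniform on $Y_a\times Y_b$. Party $a$ then holds $(x_a,y_a)$. An
extension of an extension is again an extension. Note that the joint law of all
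five coordinates of $y$ may depend on $x$. The key lemma uses this freedom to
replace any system by a much lighter one, together with a few conditions on
pair functions.

\begin{lemma}\label{lem:compress}
There are absolute constants $0<\gamma<1$ and $N_0$ with the following property.
Let $\cS$ be a system on $X$ of weight at most $N$, where $N\ge N_0$ is real.
Then there is an extension of $X$ carrying
\begin{itemize}
\item a system $\cS'$ of weight at most $N^{1-\gamma/3}$,
\item ten pair functions $\psi_{ab}$, with a modulus $Q$, and
\item at most $20\log N$ further pair functions $f$, each with a threshold
$\theta_f$,
\end{itemize}
where all these functions have norm at most $N^{11}$, such that the conditions
\[
\mathrm{(E)}\quad\sum_{ab}\psi_{ab}\equiv0\pmod Q
\qquad\text{and}\qquad
\mathrm{(T)}\quad f\le\theta_f\ \text{ for every }f
\]
have the following properties.
\begin{enumerate}[\upshape(a)]
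\item If an arbitrary tuple $(x,y)$ satisfies $\cS'$, $\mathrm{(E)}$ and
$\mathrm{(T)}$, then $x$ satisfies $\cS$.
\item For every $x$, the random tuple $(x,y)$ violates $\mathrm{(T)}$ with
probability at most $\exp(-N^{1/5})$.
\item If $x$ satisfies $\cS$, then the random tuple $(x,y)$ satisfies $\cS'$ and
$\mathrm{(E)}$ with probability at least $1-1/N$.
\end{enumerate}
\end{lemma}

We first show that iterating the lemma produces the required configurations.

\begin{theorem}\label{thm:exist}
There is a constant $C$ such that exposed $(N,C)$-configurations exist for all
large integers $N$.
\end{theorem}

\begin{proof}
Start with the space $(\ZZ/2^N\ZZ)^5$ and the system of weight $N$ consisting of
\begin{equation}\label{eq:start}
x_1+\dots+x_5\equiv0\pmod{2^N}.
\end{equation}
Put $N_1=N$ and $N_{k+1}=N_k^{1-\gamma/3}$. In round $k$, as long as
$N_k\ge N_0$, apply Lemma~\ref{lem:compress} with parameter $N_k$ to the current
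system. We end with a space $X=X_1\times\dots\times X_5$ and a system $\cS^*$ of
weight less than $N_0$. Call round $k$ \emph{small} if
$\log N_k\le\sqrt{\log N}$. Since $\log N_k$ decreases geometrically,
\begin{equation}\label{eq:sums}
\sum_k\log N_k=O(\log N)
\qquad\text{and}\qquad
\sum_{k\text{ small}}\log^2N_k=O(\log N).
\end{equation}

Take a uniform solution of~\eqref{eq:start} and perform all the random
extensions. The resulting measure $\nu$ on $X$ has uniform pair marginals. Call
a tuple \emph{good} if it satisfies $\cS^*$ and the conditions (E) and (T) of
all rounds. Enlarging $N_0$ if necessary, we have $\sum_k2/N_k\le1/2$. By~(b)
and~(c), the good tuples then have $\nu$-measure at least $1/2$.

Let $\cH$ be the following list of pair functions: the functions $\psi_{ab}$ of
all rounds, the functions $f$ of the small rounds, and the least nonnegative
residues of all terms $\varphi_a$ occurring in $\cS^*$. Each of the latter is
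assigned to some pair containing $a$. By~\eqref{eq:sums}, the vector of values
of these functions has only $N^{O(1)}$ possibilities. So there is a vector
$(c_\chi)_{\chi\in\cH}$ that is attained on a set of good tuples of
$\nu$-measure $N^{-O(1)}$. Let $\mu$ be $\nu$ conditioned on this set. Define
\[
g_{ab}=\sum_{\chi}(\chi-c_\chi)^2,
\]
where the sum is over the members of $\cH$ that belong to the pair $ab$. Let
$E_{ab}$ consist of the pairs at which $g_{ab}=0$ and all inequalities
$f\le\theta_f$ that belong to $ab$, from all rounds, are satisfied.

We check Definition~\ref{def:exposed}. Property~(ii) holds by the choice of
$\mu$. A clique satisfies (T) in every round. It also gives the members of $\cH$
the same values as some good tuple, so it satisfies $\cS^*$ and every condition
(E). Applying~(a) to the rounds in reverse order, we find that it
satisfies~\eqref{eq:start}. This proves~(i). Next, $\|g_{ab}\|\le N^{O(1)}$. If
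$g_{ab}=0$, then the inequalities of the small rounds that belong to $ab$ hold
automatically. Since $\nu$ has uniform pair marginals, (b) bounds the density of
$g_{ab}^{-1}(0)\setminus E_{ab}$ by
\[
\sum_{k\text{ not small}}\exp(-N_k^{1/5})
\le O(\log N)\exp\bigl(-2^{\sqrt{\log N}/5}\bigr)\le N^{-\log N},
\]
which gives~(iii).
\end{proof}

The proof of Lemma~\ref{lem:compress} needs some preparation. Let $p\ge7$ be a
prime. A vector $\sigma\in\FF_p^5$ is a \emph{sharing} of $w\in\FF_p$ if there
is a polynomial of degree at most $2$ with value $w$ at $0$ and value $\sigma_a$
at each $a\in[5]$. We call $\sigma_a$ the \emph{share} of party $a$. A linear
combination of sharings is a sharing of the corresponding linear combination.
The following facts from~\cite{Shamir,BGW} are instances of Lagrange
interpolation. The third uses that a product of two quadratics is determined by
five values, and this is why we need five parties.

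\begin{fact}\label{fact:share}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item Any two shares in a uniformly random sharing of $w$ are uniform on
$\FF_p^2$.
\item Two linear equations express that $\sigma$ is a sharing of some $w$. For
any three parties, $w$ is then a fixed linear combination of their shares, with
nonzero coefficients.
\item There are $\lambda_1,\dots,\lambda_5\in\FF_p$ such that
$\sum_a\lambda_a\sigma_a=w$ and $\sum_a\lambda_a\sigma_a\sigma'_a=ww'$ whenever
$\sigma$ and $\sigma'$ are sharings of $w$ and $w'$.
\end{enumerate}
\end{fact}

We use Boolean circuits made of NAND gates, and refer to their inputs and gates
as \emph{wires}. Each input is either \emph{local}, meaning that it is a
prescribed function of the data of one party, or \emph{free}. Suppose that an
\emph{intended} assignment to the free inputs has been chosen for each $x\in X$.
To \emph{share the circuit modulo $p$} is to evaluate it on $x$ and this
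assignment, and to give the parties an independent random sharing of the value
of each wire. By Fact~\ref{fact:share}(1), this is an extension.

\begin{lemma}\label{lem:circuit}
If a circuit with $s$ wires is shared modulo $p$, then there is a system of at
most $5s$ congruences modulo $p$ with the following property. An arbitrary tuple
$(x,y)$ satisfies the system if and only if $y$ consists of sharings of the wire
values in some accepting computation whose local inputs are those given by $x$.
\end{lemma}

\begin{proof}
For each wire, two congruences say that its vector is a sharing of some $w$, and
a third says that $w^2-w=0$. For a local input $\beta(x_a)$ we require
$w-\beta(x_a)=0$. For a gate with input values $w'$ and $w''$ we require
$w+w'w''-1=0$, and for the output we require $w-1=0$. By
Fact~\ref{fact:share}(3), each of these equations can be written as a sum of
five terms, each depending on the data of one party.
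\end{proof}

Here is the plan for Lemma~\ref{lem:compress}. The carry of a congruence has a
bounded number of bits, however large the modulus is. Certifying shared carries
is therefore cheaper than verifying the congruences, and this lets us halve the
system repeatedly. To use a shared carry in a sum of squares, we must lift its
shares from $\FF_p$ to $\ZZ$. The lift fails for a small proportion of the
congruences, which we flag. A single circuit accounts for the flagged
congruences of all the halving steps at once, and (E) guarantees that this
circuit reads the true data. The halving steps themselves need only the
inequalities (T), which hold for almost all pairs.

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Fix a \emph{carry circuit}, with eight free inputs, that accepts precisely when
these are the three binary digits of some $\kappa\in\{0,\dots,4\}$ followed by
the five binary digits of $\kappa^2$. Let $s_0$ be its number of wires, and put
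\[
\ell=30s_0,\qquad\gamma=\frac1{20(\ell+1)},\qquad P=N^\gamma.
\]
We assume throughout that $N$ is large. Choose distinct primes
$p_1,\dots,p_\ell\in[P,2P]$ and let $q=p_1\cdots p_\ell$. Then
\begin{equation}\label{eq:K}
K:=100Pq^2\le N^{1/8}.
\end{equation}

\smallskip\noindent\emph{Step 1: a common modulus.}
A congruence modulo $m$ can be checked with $O(\log m)$ wires: take the binary
digits of its five residues as local inputs, add the residues, and compare the
sum with $0,m,\dots,4m$. Hence $\cS$ is checked by a circuit with $O(N)$ wires
and no free inputs. Share this circuit modulo $p_1$, and multiply the
congruences of Lemma~\ref{lem:circuit} by $q/p_1$. We obtain a system $\cS_1$ of
$D_1=O(N)$ congruences modulo $q$. It implies $\cS$, and it holds for the random
extension whenever $x$ satisfies $\cS$.

\smallskip\noindent\emph{Step 2: the layers.}
Suppose that $\cS_i$ consists of $D_i>\ell$ congruences modulo $q$. For each of
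them, say $\sum_a\varphi_a\equiv0$, extend the space by an independent uniform
vector $\zeta\in(\ZZ/q\ZZ)^5$ with sum zero, and form the two congruences
\[
\sum_a\zeta_a\equiv0
\qquad\text{and}\qquad
\sum_a(\varphi_a+\zeta_a)\equiv0\pmod q.
\]
We call them \emph{items} of layer $i$, of the first and the second kind. If a
congruence of $\cS_i$ fails, then so does one of its two items.

For an item, let $\xi_1,\dots,\xi_5\in\{0,\dots,q-1\}$ be the residues of its
five terms. Distribute the primes $p_1,\dots,p_\ell$ as evenly as possible among
the $2D_i$ items. For each item, share a copy of the carry circuit modulo its
prime, with intended value $\kappa=\lfloor\sum_a\xi_a/q\rfloor$.
Lemma~\ref{lem:circuit} yields at most
\[
5s_0\lceil2D_i/\ell\rceil\le15s_0D_i/\ell=D_i/2
\]
congruences modulo each prime. By the Chinese Remainder Theorem, $\ell$
congruences, one modulo each prime, are equivalent to a single congruence modulo
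$q$. Padding with trivial congruences if necessary, we merge all of them into an
equivalent system $\cS_{i+1}$ of $D_{i+1}\le D_i/2$ congruences modulo $q$. The
random extension always satisfies $\cS_{i+1}$. We stop after $L\le2\log N$
layers, when $D_{L+1}\le\ell$.

\smallskip\noindent\emph{Step 3: the inequalities.}
Consider an item with prime $p$. The appropriate linear combinations of the
vectors on the eight input wires give $\sigma,\sigma'\in\FF_p^5$, which are
meant to be sharings of $\kappa$ and $\kappa^2$. The \emph{record} of party $a$
for this item is $z_a=(\xi_a,\sigma_a,\sigma'_a)$. By concatenating binary
expansions, we regard records as integers in $[0,Z)$, where $Z\le N$ is a fixed
power of two.

For each $a\in[5]$, choose two other parties $b$ and $c$, and let
$\alpha\sigma_a+\alpha'\sigma_b+\alpha''\sigma_c$ be the combination in
Fact~\ref{fact:share}(2). Let $A_a$ and $B_a$ be the least nonnegative residues
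of $\alpha\sigma_a+\alpha'\sigma_b$ and of $-\alpha''\sigma_c$, respectively.
Define $A_0$ and $B_0$ in the same way from $\sigma'_1,\sigma'_2,\sigma'_3$.
Each of $B_0,\dots,B_5$ is computed by a single party. A party \emph{flags} the
item if one of the numbers $B_a$ that it computes is at least $p-16$. Put
\[
\Phi(z_1,\dots,z_5)=\Bigl(\sum_{a=1}^5\xi_a\Bigr)^2
-2q\sum_{a=1}^5(A_a-B_a)\xi_a+q^2(A_0-B_0).
\]
Suppose that $\sigma$ and $\sigma'$ are sharings of $\kappa$ and $\kappa^2$ for
some $\kappa\in\{0,\dots,4\}$, and that no party flags the item. Then
$A_a\equiv B_a+\kappa$ for $a\in[5]$ and $A_0\equiv B_0+\kappa^2$ modulo $p$.
Both sides of each congruence lie in $[0,p)$, so they are equal. Hence in this
case
\begin{equation}\label{eq:square}
\Phi(z_1,\dots,z_5)=\Bigl(\sum_a\xi_a-q\kappa\Bigr)^2.
\end{equation}

Every term in the expansion of $\Phi$ depends on at most two records. We may
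therefore write $\Phi=\sum_{ab}\Phi_{ab}(z_a,z_b)$ with $|\Phi_{ab}|\le K$. Let
$f_{i,ab}$ be the sum of $\Phi_{ab}$ over the items of layer $i$. These are the
functions $f$ in the statement. There are at most $20\log N$ of them, and
$\|f_{i,ab}\|\le2D_iKZ^2\le N^{11}$.

Fix $x$, $i$ and $ab$, and consider the items of one kind in layer $i$. Because
of the vectors $\zeta$, their pairs $(\xi_a,\xi_b)$ are independent and uniform.
By Fact~\ref{fact:share}(1), the shares that $a$ and $b$ then receive are
uniform and independent of everything before. Thus the pairs $(z_a,z_b)$ of
these items are independent, and their laws do not depend on $x$. In particular,
$M_{i,ab}:=\EE f_{i,ab}$ does not depend on $x$. Applying Hoeffding's inequality
to each kind separately and using~\eqref{eq:K}, we get
\[
\mathbb P\bigl(|f_{i,ab}-M_{i,ab}|>N^{3/4}\bigr)
\le4\exp\Bigl(-\frac{N^{3/2}}{8K^2D_i}\Bigr)\le\exp\bigl(-\Omega(N^{1/4})\bigr).
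\]
So, except with probability $\exp(-N^{1/5})$,
\begin{equation}\label{eq:conc}
|f_{i,ab}-M_{i,ab}|\le N^{3/4}\qquad\text{for all $i$ and $ab$}.
\end{equation}
We give $f_{i,ab}$ the threshold $M_{i,ab}+N^{3/4}$. This establishes~(b).

\smallskip\noindent\emph{Step 4: the audit circuit.}
Put $m=\lceil\sqrt P\rceil$ and $R=\lceil\log^2N\rceil$. Split the items of each
layer into $O(N/m^2)$ \emph{blocks}, each consisting of at most $m^2$ items with
the same prime. Place the items of a block at distinct positions of an
$m\times m$ array.

We define one more circuit. For each block and each party, its local inputs are
a bit telling whether the party flags more than $R$ items of the block, and a
list of length $R$. The list contains the first positions that the party flags,
padded with blanks. For each block the circuit also has $5R$ \emph{slots} of
free inputs. A slot consists of vectors $u,v\in\{0,1\}^m$, five \emph{claimed
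records} $w_1,\dots,w_5\in[0,Z)$, and integers $U_{a,j},U'_{a,j}\in[0,Z^2)$ for
$a\in[5]$ and $j\in[m]$. All integers are written in binary. The circuit accepts
if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item No party flags more than $R$ items of any block.
\item In each slot, either $u=v=0$, or $u$ and $v$ are unit vectors and thus
point at a position. The slots of the latter sort in a block point at each of
its flagged items exactly once, and at no other position.
\item In each slot, $U_{a,j}=w_au_j$ and $U'_{a,j}=w_a^2u_j$ for all $a$ and
$j$.
\item For each layer $i$, the sum of $\Phi(w_1,\dots,w_5)$ over the slots that
point at items of this layer is at least $\sum_{ab}M_{i,ab}-10N^{3/4}$.
\end{enumerate}
In~(A4), $\Phi$ is taken with the prime of the block, and is defined to be $0$
if some $w_a$ does not encode a record. All numbers involved have $O(\log N)$
bits, so $m(\log N)^{O(1)}$ wires per block suffice. The whole circuit has at
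most $N^{1-\gamma/2}(\log N)^{O(1)}$ wires.

If (A1) holds, the intended assignment fills the slots with the flagged
positions, the true records at these positions, and the products in~(A3), and
sets the unused slots to zero. Otherwise it is zero throughout. Share the audit
circuit modulo a prime $Q\in[N^4,2N^4]$.

Let $z_{a,jk}$ be the record of party $a$ at position $(j,k)$ of a block, and
define
\[
\Psi=\sum_{\text{slots}}\ \sum_{a=1}^5\ \sum_{(j,k)}
\bigl(u_jv_k\,z_{a,jk}^2-2U_{a,j}v_k\,z_{a,jk}+U'_{a,j}v_k\bigr),
\]
where $(j,k)$ runs over the occupied positions in the block of the slot. Under
(A2) and (A3),
\begin{equation}\label{eq:psi}
\Psi=\sum_{\text{slots}}\ \sum_{a=1}^5\ \sum_{(j,k)}u_jv_k(z_{a,jk}-w_a)^2
\qquad\text{and}\qquad0\le\Psi\le5NZ^2<Q,
\end{equation}
since there are at most $N$ slots. Sharings of the input bits give, by
linearity, sharings modulo $Q$ of $u_j$, $v_k$, $U_{a,j}$ and $U'_{a,j}$. In the
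definition of $\Psi$, replace each of the products $u_jv_k$, $U_{a,j}v_k$ and
$U'_{a,j}v_k$ by its expression from Fact~\ref{fact:share}(3). The result is a
sum of $O(RLN)\le N^2$ terms. Each is a product of two factors, and each factor
depends on the data of one party. Replace the factors by their residues in
$[0,Q)$, and assign each term to a pair that contains the parties involved. This
defines the pair functions $\psi_{ab}$. They satisfy
$\|\psi_{ab}\|\le N^2Q^2\le N^{11}$, and
\begin{equation}\label{eq:lookup}
\sum_{ab}\psi_{ab}\equiv\Psi\pmod Q
\end{equation}
whenever the free input wires carry sharings of bits.

\smallskip\noindent\emph{Step 5: the system $\cS'$.}
Put $\tau=\lfloor N^{1-\gamma/2}\rfloor$ and let $i\le L$. At most $(qD_i)^\tau$
nonzero vectors in $(\ZZ/q\ZZ)^{D_i}$ have at most $\tau$ nonzero entries. A
random linear form vanishes on a given one with probability at most $1/2$. So
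there are $O(\tau\log N)$ linear forms with no common zero among these vectors.
Apply them to the congruences of $\cS_i$, and call the resulting congruences the
\emph{parity checks} of $\cS_i$. If the parity checks hold and at most $\tau$
congruences of $\cS_i$ fail, then none fails.

Let $\cS'$ consist of $\cS_{L+1}$, the system that Lemma~\ref{lem:circuit} gives
for the audit circuit, and the parity checks of $\cS_1,\dots,\cS_L$. Its weight
is at most $N^{1-\gamma/2}(\log N)^{O(1)}\le N^{1-\gamma/3}$.

\smallskip\noindent\emph{Step 6: proof of~(a).}
Let $(x,y)$ satisfy $\cS'$, (E) and (T). By Lemma~\ref{lem:circuit}, the wires
of the audit circuit carry sharings of an accepting computation. By (E),
\eqref{eq:lookup} and~\eqref{eq:psi}, we have $\Psi=0$. Hence every slot that
points at an item contains the true records of that item.

We prove by downward induction that each $\cS_i$ holds. This is given for
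$i=L+1$. Suppose that $\cS_{i+1}$ holds. Then, for every item of layer $i$, the
vectors $\sigma$ and $\sigma'$ are sharings of $\kappa$ and $\kappa^2$ for some
$\kappa\in\{0,\dots,4\}$. Using~\eqref{eq:square}, (T), (A2) and (A4), we obtain
\[
\sum_{\text{unflagged items}}\Bigl(\sum_a\xi_a-q\kappa\Bigr)^2
=\sum_{ab}f_{i,ab}-\sum_{\text{flagged items}}\Phi(z_1,\dots,z_5)
\le20N^{3/4},
\]
where the items range over layer $i$. An unflagged item that fails contributes
at least $1$ to the left-hand side. By~(A1), the layer has
$O(RN/m^2)=O(N^{1-\gamma}\log^2N)$ flagged items. Altogether at most $\tau$
items fail, and so at most $\tau$ congruences of $\cS_i$ fail. The parity checks
now show that $\cS_i$ holds. Thus $\cS_1$ holds, and therefore so does $\cS$.

\smallskip\noindent\emph{Step 7: proof of~(c).}
Let $x$ satisfy $\cS$. The random extension satisfies all the systems $\cS_i$,
and hence all parity checks. Moreover, $\sum_a\xi_a=q\kappa$ for every item. A
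given party flags the items independently, each with probability at most $96/P$,
because its shares are independent and uniform. As $m^2\le2P$, it flags more
than $R$ items of a given block with probability at most $192^R/R!\le N^{-3}$.
Hence (A1) and~\eqref{eq:conc} both hold with probability at least $1-1/N$.

Assume that they do. The intended assignment satisfies (A2) and (A3).
By~\eqref{eq:square}, $\Phi$ vanishes on the unflagged items. So the sum in~(A4)
equals $\sum_{ab}f_{i,ab}$, and (A4) follows from~\eqref{eq:conc}. The audit
circuit therefore accepts, and $\cS'$ holds. Finally, the claimed records are
the true ones, so $\Psi=0$, and (E) follows from~\eqref{eq:lookup}.
\end{proof}

Together, Theorems~\ref{thm:reduction} and~\ref{thm:exist} complete the proofs
of Theorems~\ref{thm:main} and~\ref{thm:removal}.

\end{document}
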